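# The hyperbolic Yang–Mills equation at large energy. Generic solutions bubble off the ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Dichotomy Theorem of Oh and Tataru, a finite energy Yang–Mills wave in $4+1$ dimensions either scatters or bubbles off some soliton. We identify this soliton for generic $SU(2)$ data, with no assumption on symmetry, energy or topological class. For a residual set of data in the energy space, a solution that does not scatter bubbles off the charge one instanton, and never bubbles off a non-minimal soliton. In particular, although all multi-instantons minimize the energy, none of them is a stable model for singularities. The proof shows that a bubble can be steered from the initial time by incoming radiation of arbitrarily small energy.

## 1. Introduction

In this paper we study large solutions of the hyperbolic Yang–Mills equation on $\mathbb R^{1+4}$ with structure group $SU(2)$.

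Oh and Tataru [OT1, OT2, OT3] proved that the only obstruction to global existence and scattering is the bubbling off of a soliton. Their theorem leaves open which soliton appears, and there are infinitely many families of candidates. Our first main result (Theorem 1.3) asserts that for generic data the ground state appears. Our second (Theorem 1.4) locates it: the ground state is found wherever any soliton bubbles off, and with the same velocity.

### 1.1. Hyperbolic Yang–Mills equation on $\mathbb R^{1+4}$

Let $A$ be an $\mathfrak{su}(2)$-valued connection, with covariant derivative $\mathbf D$ and curvature $F$. The equation and its conserved energy are
$$\mathbf D^\alpha F_{\alpha\beta}=0,\qquad \mathcal E=\int_{\mathbb R^4}|F|^2\,dx,\qquad |F|^2=\sum_{\alpha<\beta}|F_{\alpha\beta}|^2. \tag{1.1}$$
Both are invariant under the scaling $A\mapsto\lambda A(\lambda t,\lambda x)$.

Initial data are pairs $u=(a,e)=(A_j,F_{0j})|_{t=0}$. To fix a topological class, choose a smooth connection $a^\circ$ that is flat and homogeneous of degree $-1$ for large $|x|$, and set
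$$\mathcal X=\{(a,e)\in(a^\circ+\dot H^1)\times L^2:\ \mathbf D^je_j=0\}.$$
This is a complete metric space. Up to gauge, every finite energy data set lies in such a space [OT2].

We denote by $\mathcal D(u)\subset\{t\ge0\}$ the maximal development of $u$. The lifespan $T(u)$ is the height of the largest strip contained in $\mathcal D(u)$.

### 1.2. Solitons and bubbling

A *soliton* $Q^\beta$ is the Lorentz transform, with velocity $|\beta|<1$, of a nonflat static solution $Q$ of finite energy. Static solutions with self-dual or anti-self-dual curvature are called *instantons*. Those of charge $k$ minimize the energy in their topological class, and form a family of dimension $8k-3$ [ADHM]. The charge one instanton [BPST] is unique up to symmetries and is the *ground state*. There are also *non-minimal* static solutions, which are not instantons [SSU].

We write $A_n\to A$ in an open set if, on each compact subset and after gauge transformations, both the potentials and the curvatures converge in $L^2$.

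**Definition 1.1.** If $T(u)<\infty$, a *terminal point* of $u$ is a point $\mathfrak p=(T(u),X)\notin\mathcal D(u)$. If $T(u)=\infty$, it is a symbol $\mathfrak p=(\infty,X)$ with $|X|<1$, and $(t_n,x_n)\to\mathfrak p$ means that $t_n\to\infty$ and $x_n/t_n\to X$.

A *rescaling sequence* at $\mathfrak p$ consists of points $z_n=(t_n,x_n)\to\mathfrak p$ and scales $r_n$ with $r_n/t_n\to0$.

The *limit set* $\mathcal L(u,\mathfrak p)$ consists of the $C^2$ solutions $V$, defined on open past sets, such that $r_nA(z_n+r_n\,\cdot)\to V$ for some rescaling sequence at $\mathfrak p$. Here $A$ is the solution with data $u$.

**Theorem 1.2** (Dichotomy Theorem [OT3]). *For every $u\in\mathcal X$, either the solution is topologically trivial, global and scatters, or $\mathcal L(u,\mathfrak p)$ contains a soliton for some terminal point $\mathfrak p$.*

In [OT3] the convergence is stated on a time slab. It extends to $\mathbb R^{1+4}$ by Lemma 2.1 below.

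### 1.3. The main results

**Theorem 1.3** (Generic dichotomy). *There is a dense $G_\delta$ set $\mathcal R\subset\mathcal X$ such that for every $u\in\mathcal R$ one of the following holds.*

1. *The solution is topologically trivial, global and scatters.*
2. *The solution bubbles off the ground state. That is, there are times $t_n\nearrow T(u)$, points $x_n$ and scales $r_n\ll\min\{t_n,T(u)-t_n\}$ such that*
$$r_nA(t_n+r_nt,\,x_n+r_nx)\to Q_1^\beta\quad\text{in }\mathbb R^{1+4},$$
*where $Q_1$ is a charge one instanton and $|\beta|<1$.*

This is a consequence of a more precise statement.

**Theorem 1.4** (Generic bubbles). *Let $u\in\mathcal R$, let $\mathfrak p$ be a terminal point, and let $Q^\beta\in\mathcal L(u,\mathfrak p)$ be a soliton. Then:*

1. *$Q$ is an instanton.*
2. *$Q_1^\beta\in\mathcal L(u,\mathfrak p)$, where $Q_1$ is the charge one instanton with the same orientation as $Q$.*

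The following is immediate.

**Corollary 1.5.** *In every nontrivial topological class, generic solutions bubble off the ground state. In any class, the data that bubble off some soliton but never the ground state form a meagre set. Thus the ground state is the only possible profile of a stable one-bubble singularity, in finite or in infinite time.*

**Remark 1.6.** These results concern a sequence of times, and genericity is meant in the sense of Baire. We do not prove that every bubble of a generic solution has charge one. Nor do we decide whether finite time blow-up is itself non-generic.

The known finite time blow-up solutions of Krieger, Schlag and Tataru [KST] and of Raphaël and Rodnianski [RR] have the ground state as their profile. They lie in a symmetry class that contains no other soliton. Without symmetry, universality of the ground state was proved by Duyckaerts, Kenig and Merle [DKM] for the critical semilinear wave equation, and by the same authors with Jia [DJKM] for wave maps. There the energy is too small for any other soliton to form. For Yang–Mills, the same conclusion at low energy follows from [OT3] and the energy gap of [GKS]. At large energy such an argument is unavailable. Colbrook's recent construction [Co] shows, for wave maps, that unstable harmonic spheres do occur as profiles.

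Theorem 1.4(1) is in the spirit of the work of Colding and Minicozzi [CM] on mean curvature flow. Part (2) cannot come from a linear instability, since multi-instantons are energy minimizers. Instead we move the bubble a finite distance in its moduli space at an arbitrarily small cost, until it breaks up.

Several of our tools have well-known origins.

- Perturbing the data only outside a backward light cone is an idea of Christodoulou [Ch].
- The null decomposition in Section 5 follows [CK], and parallel transport along light cones goes back to [EM].
- Section 7 uses Almgren's frequency function and the instability scheme of [GS].
- Section 8 is a forced version of Manton's adiabatic approximation [Man, St]. We treat it as an incompressible limit, as in [Eb].

### 1.4. Overview of the paper

Section 2 collects the results that we quote. The rest of the paper has two parts. The first gives the large-scale argument.

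- **Section 3.** We construct waves that come in from past null infinity towards a soliton, and state three propositions about them.
- **Section 4.** We deduce the main theorems from these propositions.

The second part proves the three propositions.

- **Section 5.** We prove a transport estimate along light cones. It uses only the energy flux, and so holds for all large solutions.
- **Section 6.** We show that a small incoming wave can be delivered to a bubble from the initial time.
- **Section 7.** We show that such a wave makes a non-minimal soliton radiate.
- **Section 8.** We compute the motion of an instanton in a wave of long wavelength.

## 2. Notation, conventions and other preliminaries

### 2.1. Notation and conventions

We write $x=r\theta$ with $\theta\in\mathbb S^3$, and $v=t+r$. A *cap* is an open ball in $\mathbb S^3$. The causal future and past are denoted by $J^\pm$. A solution is *admissible* if it is locally a limit of smooth solutions in $C_t(H^1\times L^2)$.

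### 2.2. Local theory

We use three known results.

**(A)** [OT2] Smooth data are dense in $\mathcal X$. Admissible solutions are unique up to gauge, and obey finite speed of propagation and the local energy identity. They are smooth if the data are smooth. In the temporal gauge they depend continuously on $u$, on compact subsets of $\mathcal D(u)$.

Moreover, there is $\epsilon_0>0$ with the following property. Data on a ball, with energy at most $\epsilon_0$ on every ball of radius $\rho$, evolve for time $\rho$ in the domain of dependence. In a suitable temporal gauge, the $L^\infty(H^1\times L^2)$ norm of the solution is bounded in terms of $\rho$, the ball and the energy.

**(B)** [KT, Theorem 1] Small energy solutions are global in the Coulomb gauge. The flow is Lipschitz in $\dot H^\sigma\times\dot H^{\sigma-1}$ for $\sigma<1$ close to $1$.

**(C)** [OT1, Corollary 1.14 and Theorem 5.1] In the caloric gauge, a small energy solution satisfies
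$$\|P_k\nabla A\|_{L^\infty L^2}+2^{-\frac56k}\|P_k\nabla A\|_{L^2L^6}\le c_k,\qquad (c_k)\in\ell^2,$$
where $P_k$ are the Littlewood–Paley projections.

By (C), $P_{>k}F\to0$ in $L^\infty L^2$ as $k\to\infty$. Also $P_{\le k}F\in L^2L^\infty$, and by the equation it is Lipschitz in time with values in $L^\infty$. Hence for every $\eta>0$ a small energy solution has a gauge-covariant splitting
$$F=F^1+F^2,\qquad \|F^2\|_{L^\infty L^2}\le\eta,\qquad \|\mathbf D_xF^1\|_{L^\infty L^2}\lesssim_\eta1,\qquad \lim_{t\to-\infty}\|F^1(t)\|_{L^\infty}=0. \tag{2.1}$$

### 2.3. Weak limits

We write $A_n\rightharpoonup A$ if, after gauge transformations, $A_n\to A$ in $C_tL^2_{loc}$ and $F_n(t)\rightharpoonup F(t)$ for all $t$. The *defect* is the measure $m_t=\lim|F_n(t)-F(t)|^2dx$, taken along a subsequence. We decrease $\epsilon_0$ if necessary.

**Lemma 2.1.** *Let $A_n$ be admissible solutions of bounded energy on a truncated cone.*

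1. *Suppose that for some $\rho>0$ their energy on all balls of radius $\rho$ is at most $\epsilon_0$. Then a subsequence converges weakly to an admissible solution, and*
$$m_t(B_R(x))\le m_s(\overline B_{R+|t-s|}(x)).$$
2. *Suppose instead that only the data of $A_n$ are given, and that they converge weakly to the data of a regular solution $V$, with total defect at most $\epsilon_0/2$. Then $A_n$ exists for large $n$ on compact subsets of the cone, $A_n\rightharpoonup V$, and the total defect does not increase.*

*Proof.* (1) A weak limit $A$ exists by the bounds in (A). To see that it is admissible, fix a small ball in a time slice and use Uhlenbeck's gauge [U1] on it. Cut off the potential, and cut off the electric field on a smaller ball. Restore the Gauss law by adding a radial electric field, obtained by integrating outwards along rays.

The resulting data are small. Their magnetic field has compact support, and their electric field is $O(r^{-3})$ in $L^2(\mathbb S^3)$. So in the Coulomb gauge they are precompact in $\dot H^\sigma\times\dot H^{\sigma-1}$. By (B), the corresponding solutions converge to an admissible solution. The gauge transformations relating them to $A_n$ are locally bounded in $L^\infty H^2$, so this limit is locally gauge equivalent to $A$.

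Let $T$ denote the energy-momentum tensor. Then $\lim T[F_n-F]=\lim T[F_n]-T[F]$ is divergence free and satisfies the dominant energy condition. This gives the inequality for $m_t$.

(2) Choose $\rho$ so that $V$ has energy $\ll\epsilon_0$ on all balls of radius $2\rho$. Then apply (A), part (1) and uniqueness on successive time steps of length comparable to $\rho$. ∎

**Lemma 2.2.** *Let $\mathfrak p=(T,X)$ be a finite terminal point. Fix a Lorentz frame and $\eta>0$. Then $\mathfrak p$ has a neighborhood $N$ such that $N\setminus J^+(\mathfrak p)\subset\mathcal D(u)$, and the energy on each time slice of $N\setminus(J^+(\mathfrak p)\cup J^-(\mathfrak p))$ is at most $\eta$.*

*Proof.* Let $\nu$ be a weak limit of the energy measures along a sequence of times increasing to $T$. Let $S\subset\mathcal D(u)$ be a compact piece of a time slice, within distance $\rho$ of $\mathfrak p$ and spacelike separated from it. The causal shadow of $S$ on $\{t=T\}$ avoids $X$. Hence the energy on $S$ is $O(\nu(\overline B_{C\rho}(X)\setminus\{X\}))$, which tends to zero with $\rho$. By (A), this bound also excludes an earliest singular point near $\mathfrak p$ outside $J^+(\mathfrak p)$. ∎

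Consequently, if $V\in\mathcal L(u,\mathfrak p)$, then every open set on which $F[V]\not\equiv0$ meets the rescaled cone $J^-(\mathfrak p)$ for large $n$. If $V$ is a soliton, it follows that $(T-t_n)/r_n\to\infty$.

### 2.4. Static solutions

**(D)** [U2] A static solution $Q$ of finite energy extends smoothly to $\mathbb S^4$. Hence on $\{r>0\}$ it has a *decaying gauge*, in which $Q_0=Q_r=0$ and $|\partial^jQ|\lesssim r^{-3-j}$ for $r\ge1$.

**(E)** [BL] If the Hessian of the energy at $Q$ is nonnegative, then $Q$ is an instanton.

**(F)** [ADHM, D, Mac, Tau] The anti-self-dual connections of charge $k$, framed at infinity, form a hyperkähler manifold $\mathcal M_k$ for the $L^2$ metric. The tangent space consists of the $L^2$ solutions of $\mathbf D^+\psi=0=\mathbf D^*\psi$.

The group $SU(2)$ acts by change of framing, and the action is locally free. The Killing field of $\xi\in\mathfrak{su}(2)$ is $\xi_{\mathcal M}=\mathbf D\phi$, where $\phi$ is the harmonic section that tends to $\xi$ at infinity (see also [LT]).

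For each of the complex structures $I$, the manifold $\mathcal M_k$ is the quotient by $GL_k(\mathbb C)$ of the set of data
$$B_1,B_2\in\mathrm{End}(\mathbb C^k),\quad \imath:\mathbb C^2\to\mathbb C^k,\quad \jmath:\mathbb C^k\to\mathbb C^2,\qquad [B_1,B_2]+\imath\jmath=0,$$
which are *regular*. This means that, as $w$ runs over the words in $B_1,B_2$, the ranges of $w\imath$ span $\mathbb C^k$ and the kernels of $\jmath w$ have trivial intersection. In this description:

- translations add scalars to $B_1$ and $B_2$, and dilations multiply all four maps by a constant;
- the flow of $I\xi_{\mathcal M}$ belongs to the action $(\imath,\jmath)\mapsto(\imath G^{-1},G\jmath)$ of $SL_2(\mathbb C)$;
- $\jmath\imath$ is, up to a constant, the complex moment map $\mu_J+i\mu_K$ of $SU(2)$, where $I,J,K$ is a quaternionic triple.

## 3. Incoming waves and summary of the main propositions

### 3.1. Incoming waves

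Let $h\in C_c^\infty((1,\infty))$ satisfy $\int h=\int sh=0$. Let $\zeta$ be a smooth $\mathfrak{su}(2)$-valued tangent vector field on $\mathbb S^3$. Set
$$\mathfrak a_0=0,\qquad \mathfrak a_j(t,x)=\int_{\mathbb S^3}h(t+x\cdot\omega)\,\zeta_j(\omega)\,d\omega. \tag{3.1}$$
This is a divergence free solution of the free wave equation, and it vanishes for $v\le1$. For $t\le0$, the substitution $s=t+x\cdot\omega$ gives
$$\mathfrak a=r^{-3/2}\int h(s)(v-s)_+^{1/2}\,G\Big(\frac{v-s}r,\theta\Big)ds,\qquad G\text{ smooth},\quad G(0,\theta)=c\zeta(\theta).$$
Let $Z$ stand for translations and rotations. By the moment conditions,
$$|Z^I\mathfrak a|\lesssim r^{-3/2}v^{-1}\qquad(t\le0). \tag{3.2}$$
For bounded $v$ we have $\mathfrak a=r^{-3/2}g+O(r^{-5/2})$, where $g(v,\theta)=c\zeta(\theta)\int h(s)(v-s)_+^{1/2}ds$. By Plancherel's theorem,
$$\mathcal E(\mathfrak a)\simeq\|\partial_vg\|^2_{L^2(dv\,d\theta)}\simeq\|h\|^2_{\dot H^{-1/2}}\|\zeta\|^2_{L^2}. \tag{3.3}$$

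For $V=Q+w$ in the gauge $\mathbf D^\alpha_Qw_\alpha=0$, equation (1.1) becomes
$$\partial_t^2w+\mathcal Jw=N(w),\qquad N(w)=O(w\,\mathbf Dw)+O(w^3). \tag{3.4}$$
On $w_0$, the operator $\mathcal J$ is $\mathbf D^*\mathbf D$. On spatial 1-forms it is the Hessian of the energy plus $\mathbf D\mathbf D^*$, which equals the covariant Laplacian plus a symmetric term linear in $F[Q]$.

**Lemma 3.1.** *In each of the following cases, (1.1) has a smooth solution $V=Q+\mathfrak a+y$ on $\{t\le0\}$, with $y$ supported in $\{v\ge1\}$ and*
$$\sum_{|I|\le10}\|\nabla_{t,x}Z^Iy(t)\|_{L^2}\lesssim\varepsilon\langle t\rangle^{-\kappa}.$$

1. *$\mathfrak a$ is $\varepsilon$ times a fixed wave (3.1), $\varepsilon$ is small, and $\kappa=\frac12$.*
2. *$\mathfrak a$ is fixed and takes values in a line of $\mathfrak{su}(2)$, $Q$ is replaced by $\lambda^{-1}Q(x/\lambda)$, $\varepsilon=\lambda^2$ is small, and $\kappa=2$.*

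*Proof.* We solve (3.4) from $t=-\infty$. On the support of $w$ we have $r\ge1+|t|$, so we may use the decaying gauge. By (3.2) and (D), the error of $w=\mathfrak a$ is $O(\varepsilon\langle t\rangle^{-1-\kappa})$ in $L^2$, together with its $Z$-derivatives. In case (2) this uses $[\mathfrak a,\partial\mathfrak a]=0$.

The terms linear in $y$ are bounded by $\langle t\rangle^{-3/2}(|\nabla y|+|y|/v)$. Hardy's inequality and Gronwall's lemma control them. By the Sobolev inequality on spheres, the higher order terms are $O(\varepsilon^2\langle t\rangle^{-1-2\kappa})$ in $L^2$. Thus the energy estimate yields a contraction, and higher regularity follows from the same estimates.

Finally, $\mathbf D_Q^\alpha w_\alpha$ solves a homogeneous linear wave equation with integrable coefficients of the same kind. Its energy tends to zero at $t=-\infty$, so it vanishes. ∎

These solutions have energy $\mathcal E(Q)+\mathcal E(\mathfrak a)$. For bounded $v$ they satisfy
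$$V=O(r^{-3/2}),\qquad F[V]=r^{-3/2}\,dv\wedge\partial_vg+O(r^{-2})\qquad(t\to-\infty). \tag{3.5}$$

**Definition 3.2.** An *incoming wave over $Q$* is a smooth solution $V$, defined on a past set containing $\{t\le0\}$, which equals $Q$ for $v\le1$ and satisfies (3.5) with a smooth tangential *profile* $g$. Its *cost* is $\|\partial_vg\|_{L^2}^2$. It *comes from* a cap $\Gamma$ if $g$ is supported in $\{\theta\in\Gamma\}$.

A solution $V_\infty$ is *accessible* from $Q$ along a sequence of caps $\Gamma_j$ if there are incoming waves $V_j$ from $\Gamma_j$, of cost at most $1/j$, such that a subsequence of their time translates converges to $V_\infty$.

Near past null infinity, a Lorentz transformation multiplies $v$ and $1/r$ by a smooth positive function of $\theta$, and acts on $\theta$ by a Möbius map. Hence $V^\beta$ also satisfies (3.5), with a comparable cost and with $\Gamma$ replaced by its image. It equals $Q^\beta$ for $v\le v_0$, where $v_0=v_0(\beta)>0$.

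### 3.2. The main propositions

The first proposition realizes a small incoming wave over a bubble by a small change of the initial data.

**Proposition 3.3** (Insertion). *Let $Q^\beta\in\mathcal L(u,\mathfrak p)$, let $\Theta\subset\mathbb S^3$ be uncountable, and let $d>0$ be small. Then there is a cap $\Gamma$ meeting $\Theta$ with the following property.*

*Let $V$ be an incoming wave over $Q$ from $\Gamma$, of cost at most $d$, and let $K$ be a compact subset of the domain of $V^\beta$. Then there are $u_n'\in\mathcal X$ and a rescaling sequence at $\mathfrak p$ such that*
$$\limsup_n\|u_n'-u\|^2_{\mathcal X}\lesssim_\beta d,$$
*and the rescaled solutions with data $u_n'$ converge weakly to $V^\beta$ near $K$, with total defect $\lesssim_\beta d$.*

The other two describe what such waves do to a soliton.

**Proposition 3.4** (Non-minimal solitons). *Suppose that $Q$ is not an instanton. Then there is an uncountable set $\Theta\subset\mathbb S^3$ with the following property. Along any sequence of caps meeting $\Theta$, there is an accessible solution $V_\infty$ none of whose Lorentz transforms belongs to any limit set $\mathcal L(u,\mathfrak p)$.*

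**Proposition 3.5** (Instantons). *Let $Q\in\mathcal M_k$, let $I$ be one of the complex structures, let $\xi\in\mathfrak{su}(2)$, and let $\tau>0$. Then the instanton $\exp(\tau I\xi_{\mathcal M})Q$ is accessible from $Q$ along any sequence of caps.*

## 4. Proof of the main results

### 4.1. The residual set

The space-time, together with the points $(\infty,X)$, has a countable base of open sets $B$. Consider such a set $B$, a finite union $K$ of closed rational cubes, a connection $W$ from a countable $C^1$-dense family on $K$, and $j\in\mathbb N$.

Let $\mathcal U(B,K,W,j)$ be the set of $u\in\mathcal X$ for which there are $z=(t,x)\in B$ and $0<r<t/j$ such that:

- $z+rK\subset\mathcal D(u)$;
- in some gauge, $rA(z+r\,\cdot)$ and its curvature are at distance less than $1/j$ in $L^2(K)$ from $W$ and $F[W]$.

By (A), each of these countably many sets is open. We define $\mathcal R$ as the complement of the union of their boundaries. It is a dense $G_\delta$ set, and
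$$u\in\mathcal R\cap\overline{\mathcal U(B,K,W,j)}\quad\Longrightarrow\quad u\in\mathcal U(B,K,W,j). \tag{4.1}$$

**Lemma 4.1.** *Let $u\in\mathcal R$, let $Q^\beta\in\mathcal L(u,\mathfrak p)$, and let $\Theta$ be uncountable. Then there are caps $\Gamma_j$ meeting $\Theta$ such that $V_\infty^\beta\in\mathcal L(u,\mathfrak p)$ whenever $V_\infty$ is accessible from $Q$ along $\Gamma_j$.*

*Proof.* Take the caps given by Proposition 3.3 with $d=1/j$, for large $j$. Fix a basic neighborhood $B$ of $\mathfrak p$, a set $K$ in the domain of $V_\infty^\beta$, and an integer $m$. Choose $W$ very close to $V_\infty^\beta$ on $K$.

Apply Proposition 3.3 to the waves $V_j$ and the corresponding translates of $K$. For large $j$ we obtain elements of $\mathcal U(B,K,W,m)$ within distance $O(j^{-1/2})$ of $u$. By (4.1), $u$ belongs to this set. Now let $B$ shrink, $K$ grow and $m\to\infty$. ∎

By a diagonal argument, $\mathcal L(u,\mathfrak p)$ is also closed under translations, dilations and local limits.

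### 4.2. Proof of Theorem 1.4

Part (1) follows from Lemma 4.1 and Proposition 3.4.

For part (2), we may assume after a reflection that $Q$ is anti-self-dual. Let $k\ge1$ be the least charge of an anti-self-dual instanton $Q'$ with $(Q')^\beta\in\mathcal L(u,\mathfrak p)$. Let $\mathcal K\subset\mathcal M_k$ be the set of all such framed instantons of charge $k$. By Lemma 4.1 and Proposition 3.5, $\mathcal K$ is invariant under all the flows $\exp(\tau I\xi_{\mathcal M})$. We must show that $k=1$.

**Step 1: $\mathcal K$ is compact modulo translations and dilations.** Given a sequence in $\mathcal K$, normalize it so that $\sup|F|=|F(0)|=1$. By [U1], a subsequence converges in $C^\infty_{loc}$ to a nonflat instanton, whose Lorentz transform again lies in $\mathcal L(u,\mathfrak p)$. By minimality this instanton has charge $k$. So no energy is lost, and the convergence takes place on $\mathbb S^4$. After passing to a further subsequence, it takes place in $\mathcal M_k$.

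**Step 2: Choice of a flow.** The field $J\xi_{\mathcal M}$ is, up to sign, the gradient of $\langle\mu_J,\xi\rangle$, and it does not vanish for $\xi\ne0$. Hence $\mathcal K$ contains a point at which $\jmath\imath\ne0$, and we may translate it so that $\operatorname{tr}B_1=\operatorname{tr}B_2=0$.

The matrix $\jmath\imath$ is traceless, so it is not scalar. We may therefore choose a unitary basis of $\mathbb C^2$ in which $(\jmath\imath)_{12}\ne0$. Let $\gamma_\tau\in\mathcal K$ be the orbit of our point under $G=\operatorname{diag}(e^\tau,e^{-\tau})$.

**Step 3: Conclusion.** By Step 1 there are $\tau_n\to\infty$ and $\rho_n>0$ such that $\rho_n^{-1}\gamma_{\tau_n}$ converges in $\mathcal M_k$. No translation is needed, because the traces of $B_1$ and $B_2$ stay zero.

Along this sequence, $(\jmath\imath)_{12}$ is a nonzero constant times $e^{2\tau_n}\rho_n^{-2}$. Hence $\rho_n\gtrsim e^{\tau_n}$, and the other entries of $\jmath\imath$ tend to zero. For a word $w$ of length $|w|\ge1$,
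$$\jmath w\imath=O\big(e^{2\tau_n}\rho_n^{-2-|w|}\big)\to0.$$

So in the limit, $\jmath\imath$ has rank at most one and $\jmath w\imath=0$ for every nonempty word $w$. The limit is regular, so this forces $B_1=B_2=0$. Then $\imath$ is surjective and $\jmath$ is injective, whence $k=\operatorname{rank}\jmath\imath\le1$. ∎

Theorem 1.3 follows from Theorems 1.2 and 1.4, together with the remark after Lemma 2.2.

## 5. Transport along light cones

Consider a solution in a shell $\{0\le v\le\ell,\ t\le-L\}$, with $L\ge\ell$. We regard the components
$$\alpha=F(\partial_t+\partial_r,\partial_\theta),\quad \underline\alpha=F(\partial_t-\partial_r,\partial_\theta),\quad \varrho=F_{tr},\quad \sigma=F_{\theta\theta'}$$
as tensors on the unit sphere. Set
$$\Phi=\tfrac12r^{1/2}\alpha,\qquad \varphi(t)^2=\int_{0\le v\le\ell}\big(r^{-2}|\underline\alpha|^2+|\varrho|^2+r^{-4}|\sigma|^2\big)\,dx.$$
The last integrand is the energy flux density through the cones $\{v=const\}$. Hence $\int\varphi^2dt\lesssim\ell\,\mathcal E$.

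Unmarked norms and inner products in Sections 5 and 6 are those of $L^2(dv\,d\theta)$. In particular $\|\Phi(t)\|^2$ is bounded by the energy in the shell. For an incoming wave, $\Phi\to\partial_vg$ as $t\to-\infty$.

A *cone gauge* is one in which $A_r=0$ in the shell and $A(\partial_t-\partial_r)=0$ on $\{v=0\}$. It is determined by a frame on one sphere of this cone. Let $\varkappa(t)$ be the $L^2(\mathbb S^3)$ norm of $A_\theta$ on $\{v=0\}$. On that cone $(\partial_t-\partial_r)A_\theta=\underline\alpha$. Applying the flux bound on dyadic time intervals gives
$$\varkappa(t)\lesssim\varkappa(t_0)+\mathcal E^{1/2}\big(1+\log(t/t_0)\big)\qquad(t\le t_0). \tag{5.1}$$
Integration in $r$ gives
$$\|A_\theta(t)\|\lesssim_{\ell,\mathcal E}\varkappa(t)+|t|^{-1/2},\qquad \|A_t(t)\|\lesssim_\ell|t|^{-3/2}\varphi(t). \tag{5.2}$$

**Lemma 5.1.** *Suppose that on a time interval $[t_1,-L]$ we have $\int\varphi^2dt\le f$ and $\varkappa(t)\le M(1+\log(|t|/L))$. Then for every $\mathfrak{su}(2)$-valued 1-form $\psi(v,\theta)$ on the sphere,*
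$$|\langle\Phi(t_1)-\Phi(-L),\psi\rangle|\lesssim_{\ell,\mathcal E}L^{-1/2}f^{1/2}\Big(\|\psi\|+\|\nabla_\theta\psi\|+(M+L^{-1/2})\|\psi\|_{L^\infty}\Big).$$

*Proof.* Adding the angular component of (1.1) to the Bianchi identity gives
$$(\partial_t-\partial_r)\Phi+[A_t,\Phi]=\tfrac12r^{1/2}\Big(-\frac{\underline\alpha}{2r}+r^{-2}\mathbf D^b\sigma_{b\,\cdot}-\mathbf D_\theta\varrho\Big).$$
Pair this with $\psi$ and integrate by parts on the sphere. By (5.2),
$$\Big|\frac d{dt}\langle\Phi,\psi\rangle\Big|\lesssim|t|^{-1}\varphi(t)\Big(\|\psi\|+\|\nabla_\theta\psi\|+(\varkappa(t)+|t|^{-1/2})\|\psi\|_{L^\infty}\Big).$$
The lemma follows by the Cauchy–Schwarz inequality in $t$. ∎

This proof needs only that $A$ and $F$ be square integrable and satisfy the equations in the sense of distributions. Reversing time gives the same estimate for outgoing shells.

## 6. Insertion of an incoming wave

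In this section we prove Proposition 3.3. We write $Q$ and $V$ for $Q^\beta$ and $V^\beta$. The cap is chosen in the present Lorentz frame and then mapped back to the rest frame.

We use the rescaled coordinates, in which the initial slice is $\{t=-R_n\}$ with $R_n\to\infty$. Choose smooth $u_n\to u$ whose rescaled solutions $A_n$ still converge to $Q$.

**Step 1: Choice of the gauge and of the cap.** Fix a large $L_1$. After a generic small translation along the world line of $Q$, and a generic choice of $L_1$, Fubini's theorem lets us assume that $A_n\to Q$ also in $L^2_{loc}(\{v=0\})$ and in $L^2(\{v=0,\ t=-L_1\})$.

Put $Q$ in the cone gauge that is asymptotic to its decaying gauge. Then $\varkappa(t)=O(|t|^{-2})$ for $Q$. Put $A_n$ in the cone gauge given by the corresponding frame at $t=-L_1$. The changes of gauge solve linear ODEs whose coefficients converge in $L^2$. Hence the curvatures still converge in these gauges. By (5.1), $\varkappa_n(t)\lesssim\log|t|$.

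Let $\nu_n$ be the angular distribution of the flux of $A_n$ through $\{v=0,\ t\le-L_1\}$. These are bounded measures on $\mathbb S^3$, so a subsequence converges weakly. Some point of $\Theta$ is not an atom of the limit. We choose a cap $\Gamma$ centered there, so small that
$$\limsup_n\nu_n(3\Gamma)\le d. \tag{6.1}$$

**Step 2: The perturbed data.** Fix $\ell$ with $K\subset\{v<\ell-1\}$. Cut off $g$ smoothly between $v=\ell$ and $v=2\ell$. By Hardy's inequality we still have $\|\partial_vg\|^2\lesssim d$.

On the initial slice, in the cone gauge, add $r^{-1/2}g$ to $a_\theta$ and add $r^{-1/2}\partial_vg$ to $e_\theta$. To restore the Gauss law, add to $e_r$ the function $\varsigma$ that vanishes for $v\le0$ and solves
$$\partial_r(r^3\varsigma)=-r^{1/2}\mathbf D^b\partial_vg_b-r^{1/2}[g^b,\,e_b+r^{-1/2}\partial_vg_b].$$
By (5.1) and (5.2), $\|r^3\varsigma\|_{L^2(\mathbb S^3)}\lesssim R_n^{1/2}\log R_n$. Hence $\varsigma\to0$ in $L^2(\mathbb R^4)$.

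This defines smooth data $u_n'$, which differ from $u_n$ only in $\{v\ge v_0,\ \theta\in\Gamma\}$. The added potential is $O(R_n^{-3/4})$ in $L^4(\mathbb R^4)$. Its covariant angular derivatives are $O(R_n^{-1}\log R_n)$ in $L^2(\mathbb R^4)$. Therefore $\limsup\|u_n'-u\|_{\mathcal X}^2\lesssim d$.

In the original coordinates, each initial shell $\{0\le v\le\ell'\}$ either shrinks in measure or escapes to infinity as $n\to\infty$. So the energy of $u_n$ in it tends to zero. Writing $A_n'$ for the solution with data $u_n'$, we obtain
$$\Phi[A_n'](-R_n)\to\partial_vg\quad\text{in }L^2(dv\,d\theta). \tag{6.2}$$

**Step 3: Energy bounds and the weak limit.** Fix any $\ell'\ge2\ell$. Along a causal curve, $\dot v\ge\frac12r^2|\dot\theta|^2$. So within $\{0\le v\le\ell',\ t\le-L\}$ such a curve turns by an angle $O((\ell'/L)^{1/2})$. For large $L$, it follows that $A_n'$ coincides with $A_n$ in this shell outside $\{\theta\in2\Gamma\}$.

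Apply the energy identity in the shell, with an angular cutoff equal to one on $2\Gamma$ and supported in $3\Gamma$. The inflow through $\{v=0\}$ is bounded by (6.1). The error from the cutoff is
$$\lesssim_\Gamma\int_{-R_n}^{-L}|t|^{-1}\varphi(t)\,dt\lesssim(\ell'/L)^{1/2}.$$
Thus for large $L$ and $n$, the energy of $A_n'$ in $\{0\le v\le\ell',\ \theta\in2\Gamma\}$ is $O(d)$ at all times $t\le-L$. By (A), $A_n'$ exists up to time $-L$ in $\{v\le\ell'\}$.

Between the times $-L$ and $-L_1$, the inflow through $\{v=0\}$ converges to that of $Q$, which is $O(L_1^{-4})$. So $A_n'$ exists up to time $-L_1$, with small energy in the shell.

Since $\ell'$ is arbitrary, Lemma 2.1 gives an admissible weak limit $U$ on $\{t\le-L_1\}$. It equals $Q$ for $v\le v_0$ and has small energy in $\{v\ge0\}$. Its total defect is $O(d)$.

The transformations to the cone gauge are locally bounded in $H^1$, so we may also pass to the limit in that gauge. Apply Lemma 5.1 to $A_n'$ on $[-R_n,-L]$, with $M\simeq\log L$, and use (6.2). Letting $n\to\infty$ and then $L\to\infty$ gives
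$$\Phi[U](t)\rightharpoonup\partial_vg\qquad(t\to-\infty). \tag{6.3}$$
The remaining task is to show that $U=V$.

**Step 4: Compactness of $U$ in frequency.** In the rest frame of $Q$, cut off the decaying gauge potential inside a large ball, and evolve it with zero electric field. We do this on the rest frame slice through the center of $Q$ at time $-L_1$. This gives a small energy solution. If $L_1$ is large, it agrees with $Q$ near the sphere $\{v=0,\ t=-L_1\}$.

Glue its data inside this sphere to the data of $U$ outside. The result is a small energy data set on $\mathbb R^4$, whose backward evolution coincides with $U$ in $\{v\ge0\}$. Hence $F[U]$ has the splitting (2.1) there.

**Step 5: Strong convergence of the profile.** Let $\Phi=\Phi[U]$ on the shell $\{0\le v\le\ell\}$. Since $\varphi\in L^2_t$, we can choose $L\to\infty$ with $L\varphi(-L)^2\to0$. We claim that along this sequence
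$$\|\chi\,(\Phi(-L)-\partial_vg)\|\to0\qquad\text{for every }\chi\in C_c^\infty((0,\ell)). \tag{6.4}$$

Let $S$ be multiplication by $\chi$ followed by a mollifier in $v$. Let $\Pi_{\le m}$ and $\Pi_m$ be smooth Littlewood–Paley projections for the Hodge Laplacian on $\mathbb S^3$. We consider three ranges of the angular frequency $m$.

*High frequencies.* By (5.2), the Cartesian components of $U$ are bounded in $L^2(dx)$ on the shell. So (2.1) gives a splitting $\Phi=\Phi^1+\Phi^2$ with
$$\|\Phi^2\|\lesssim\eta,\qquad\|\partial_v\Phi^1\|+L^{-1}\|\nabla_\theta\Phi^1\|\lesssim_\eta1.$$
Hence $\chi\Phi-S\Pi_{\le CL}\Phi$ is as small as we wish, uniformly in $L$, if the mollifier is fine enough and $C$ is large enough. We fix $S$ and $C$.

*Low frequencies.* Let $\Pi=\Pi_{\le\sqrt L}$ and $\psi=\Pi S^*S\Pi(\Phi(-L)-\partial_vg)$. By Bernstein's inequality, $\|\nabla_\theta\psi\|\lesssim L^{1/2}$ and $\|\psi\|_{L^\infty}\lesssim L^{3/4}$. Apply Lemma 5.1 on $(-\infty,-L]$, now with $M=O(L^{-2})$. Together with (6.3), it gives
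$$\|S\Pi(\Phi(-L)-\partial_vg)\|^2\lesssim\Big(\int_{-\infty}^{-L}\varphi^2dt\Big)^{1/2}\to0.$$

*Intermediate frequencies $\sqrt L\le m\le CL$.* Put $X=r^{1/2}F_{r\theta}$ and $Y=r^{1/2}F_{t\theta}$. Both equal $\Phi+o(1)$ in $L^2$. The Bianchi identity and the Gauss law read
$$d_\theta X=r^{1/2}\partial_r\sigma-[U_\theta\wedge X],\qquad \operatorname{div}_\theta Y=-r^{-1/2}\partial_r(r^3\varrho)-[U^b,Y_b].$$
After $S$ is applied, the first terms on the right are $O(L\varphi(-L))=o(L^{1/2})$ in $L^2$. They contribute $o(1)$ to $S\Phi$ in this range of $m$.

For the brackets we use $\|U_\theta\|\lesssim L^{-1/2}$, and split $X$ and $Y$ according to (2.1), with a new value of $\eta$. The projection $\Pi_m$ maps $L^1(\mathbb S^3)$ to $L^2(\mathbb S^3)$ with norm $O(m^{3/2})$. So the parts coming from $F^2$ contribute at most
$$\sum_mm^{-1}m^{3/2}L^{-1/2}\eta\lesssim C^{1/2}\eta.$$
The parts coming from $F^1$ are $o(L^{3/2})$ in $L^\infty$, and contribute at most
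$$\sum_m\min\{m^{1/2}L^{-1/2},\ o(L)\,m^{-1}\}=o(1).$$
Since $\eta$ is arbitrary, (6.4) follows.

**Step 6: Identification of the limit.** Put $V$ in the cone gauge as well. Let $b=U-V$ and $\delta F=F[U]-F[V]$ on the shell $\{0\le v\le\ell-1\}$. Both vanish for $v\le v_0$. By (3.5), (6.4) and $\varphi(-L)\to0$, we have $\|\delta F(-L)\|_{L^2(dx)}\to0$ along our sequence.

Since $b_r=0$, integration in $r$ gives $\|b\|_{L^2(dx)}\lesssim_\ell\|\delta F\|_{L^2(dx)}$. Relative to the connection $U$, the form $\delta F$ satisfies the Yang–Mills and Bianchi equations with sources of size $|b|\,|F[V]|$. Combine the local energy identities for $U$ and $V$ with the equations for $U$ tested against $F[V]$. As $|F[V]|\lesssim|t|^{-3/2}$, we get
$$\|\delta F(t)\|^2_{L^2(dx)}\le\|\delta F(-L)\|^2_{L^2(dx)}+C\int_{-L}^t|s|^{-3/2}\|\delta F(s)\|^2_{L^2(dx)}\,ds.$$
By Gronwall's lemma, $U=V$ in $\{v\le\ell-1\}$ at all sufficiently negative times. Lemma 2.1(2) now carries the weak convergence $A_n'\rightharpoonup V$, with defect $O(d)$, forward to $K$. ∎

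## 7. Non-minimal solitons radiate

In this section we prove Proposition 3.4.

By (E), the Hessian at $Q$ has a negative direction. We may take it to have compact support, since a point has zero capacity in $\mathbb S^4$. We may then project it onto the kernel of $\mathbf D^*$. Hence the bottom of the spectrum of $\mathcal J$ is an eigenvalue $-\mu^2<0$ of finite multiplicity. Its eigenfunctions satisfy $\psi_0=0$ and $\mathbf D^*\psi=0$, because $\mathbf D^*\mathcal J=\mathbf D^*\mathbf D\mathbf D^*$.

### 7.1. The far field of an unstable mode

**Lemma 7.1.** *Let $\psi\ne0$ be such an eigenfunction. In the decaying gauge, $\tilde f(r)=e^{\mu r}r^{3/2}\psi(r\,\cdot)$ converges in $L^2(\mathbb S^3)$ to a nonzero tangential field $\psi_\infty$. Moreover,*
$$\int_r^{r+1}\big(r^2\|\tilde f'\|^2+\|\nabla_\theta\tilde f\|^2\big)\lesssim1. \tag{7.1}$$

*Proof.* Norms here are those of $L^2(\mathbb S^3)$. The function $f=r^{3/2}\psi$ solves
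$$f''=\mu^2f+r^{-2}\Lambda f,\qquad \Lambda=-\mathbf D_\theta^2+\tfrac34+O(r^{-2}).$$
The operator $\Lambda$ is symmetric, and $\Lambda'=O(r^{-3})\Lambda$ in the sense of quadratic forms. By unique continuation, $f$ does not vanish on any half-line. Put
$$k=r^{-2}\langle\Lambda f,f\rangle,\qquad P=\mu^2\|f\|^2+k-\|f'\|^2,\qquad n=-\langle f',f\rangle/\|f\|^2.$$
Then $P'=-\frac2r(1+O(r^{-2}))k$ and $P\to0$, so $P>0$ for large $r$. Integration by parts gives
$$-\langle f',f\rangle-\mu\|f\|^2=\int_r^\infty\big(\|f'+\mu f\|^2+k\big). \tag{7.2}$$
In particular $f(r)\ne0$ and $n>\mu$.

By the Cauchy–Schwarz inequality, $n'\le-P/\|f\|^2$. So the positive quantity $M=P/\|f\|^2+n^2-\mu^2$ satisfies $M'\le P'/\|f\|^2$. The same inequality gives $M\le k/\|f\|^2$. Thus
$$M'\le-\tfrac2r(1-Cr^{-2})M.$$
It follows that $n-\mu\lesssim M\lesssim r^{-2}$. Hence $\|\tilde f\|$ has a positive limit, and (7.1) follows from (7.2).

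For smooth $\phi$, the function $y=\langle\tilde f,\phi\rangle$ satisfies $y''-2\mu y'=O(r^{-2})$. It is bounded, so $y'=O(r^{-2})$. Thus $\tilde f$ converges weakly, and by (7.1) it converges strongly. The limit is tangential because $\mathbf D^*\psi=0$. ∎

### 7.2. Proof of Proposition 3.4

Let $\Theta$ be the support of $\psi_\infty$ for one fixed eigenfunction $\psi$. Let $\delta>0$ be small. The estimates below are uniform, so that $\delta$ can be fixed in advance, depending only on $Q$.

**Step 1: Exciting the unstable mode.** Given a cap meeting $\Theta$, choose $\zeta$ supported in it with $\int\langle\zeta,\psi_\infty\rangle\ne0$. Choose $h$ with $\int he^{-\mu s}ds\ne0$. Let $Q+w$ be the solution of Lemma 3.1(1), and set
$$c(t)=e^{-\mu t}\langle\partial_tw+\mu w,\psi\rangle_{L^2(\mathbb R^4)}.$$
By (3.4) and Lemma 7.1, $c'(t)=e^{-\mu t}\langle N(w),\psi\rangle=O(\varepsilon^2\langle t\rangle^{-3/2})$. Also,
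$$c(-\infty)=2\mu\iint e^{-\mu v}\langle g,\psi_\infty\rangle\,dv\,d\theta,$$
which is a nonzero constant times $\varepsilon$. Hence $|c(0)|\simeq\varepsilon$.

**Step 2: Growth.** Let $\|w\|_X$ be the covariant $H^5$ norm of $\mathbf D_{t,x}w$. Then $\|N(w)\|_{H^5}\lesssim\|w\|_X^2$ for small $w$. By the spectral theorem, the linear flow in $X$ is $e^{\mu t}$ times the projection onto the growing modes at the bottom eigenvalue, up to an error $O(e^{\mu't})$ with $\mu/2<\mu'<\mu$.

We have $\|w(0)\|_X\lesssim\varepsilon$. By Step 1, the projection of the data has size $b\simeq\varepsilon$. Let $t_\varepsilon$ be defined by $be^{\mu t_\varepsilon}=\delta$. A bootstrap argument in Duhamel's formula gives
$$\|w(t_\varepsilon+t)-\delta e^{\mu t}\psi^\varepsilon\|_X\le C\delta^2e^{2\mu t}+o(1)\qquad(\varepsilon\to0),$$
locally uniformly in $t\le0$. Here $\psi^\varepsilon$ is a normalized eigenfunction, and $C$ depends only on $Q$.

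For the $j$-th cap, choose $\varepsilon$ so small that the cost and the $o(1)$ term are below $1/j$. A subsequence of the translated solutions converges to a solution $V_\infty=Q+w$ on $\{t\le0\}$. It satisfies $\|w(0)-\delta\psi\|_X\lesssim\delta^2$, where $\psi$ now denotes a possibly different normalized eigenfunction, and $\partial_tw(0)$ is compared with $\delta\mu\psi$.

For a fixed large $R$, the energy outside $B_R$ is small. By Lemma 2.1, the convergence extends to the region $\{t\ge0,\ r>R+t\}$. Thus $V_\infty$ is accessible.

**Step 3: $V_\infty$ radiates.** In the region $\{r>R+t\}$ the coefficients of $\mathcal J+\Delta$ are integrable in time. Also $e^{\mu t}\psi$ is bounded in $X$ there, by Lemma 7.1. The energy estimate in this region therefore gives
$$\|w(t)-\delta e^{\mu t}\psi\|_X\lesssim\delta^2(1+t)\qquad(0\le t\le2\delta^{-1/2}).$$

Take $L\simeq\delta^{-1/2}$, and consider the outgoing shell $\Sigma=\{R+1\le r-t\le R+2\}$. Use the cone gauge that agrees with the present gauge on a boundary sphere at time $L$. At that time the two gauges differ by $O(\delta)$, and $F[Q]$ is $O(L^{-5/2})=o(\delta)$ in $L^2(\Sigma)$. By Lemma 7.1, the outgoing analogue of $\Phi$ satisfies
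$$\Phi(L)=\pm\delta\mu e^{\mu(t-r)}\psi_\infty+o(\delta)\qquad(\delta\to0).$$
Hence there is a test form $\phi$, bounded in $C^1$, with $|\langle\Phi(L),\phi\rangle|\gtrsim\delta$.

The energy in $\{r>R+t\}$ at time $L$ is $O(\delta^2+L^{-4})=O(\delta^2)$, and it bounds all later fluxes. The error in Lemma 5.1 is therefore $O(L^{-1/2}\delta)=o(\delta)$, and
$$|\langle\Phi(t),\phi\rangle|\gtrsim\delta\qquad\text{for all }t\ge L. \tag{7.3}$$
The same holds if $\Sigma$ and $L$ are moved slightly.

**Step 4: $V_\infty$ is not a limit.** Suppose that $V_\infty^\beta\in\mathcal L(u,\mathfrak p)$. We work in the Lorentz frame in which the limit is $V_\infty$. As in Step 1 of Section 6, we may assume that the rescaled solutions converge in the cone gauge.

Choose $L'$ so large that $(L')^{-1/2}\log L'\ll_{\mathcal E(u)}\delta$. For large $n$, the bound (7.3) holds at time $L'$ for the $n$-th rescaled solution. Apply Lemma 5.1 from time $L'$ onwards, to smooth approximations of $u$, using only the total energy of $u$ to bound the flux. We conclude that the corresponding shell $\Sigma_n$ carries energy $\gtrsim\delta^2$ at all rescaled times $t\ge L'$, for as long as it lies in $\mathcal D(u)$.

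Suppose first that $T(u)=\infty$. In the unscaled coordinates, $t-|x|\simeq t_n$ on $\Sigma_n$. So along a sparse subsequence the shells are disjoint. This contradicts the finiteness of the energy.

Suppose now that $\mathfrak p$ is finite. The curvature of $V_\infty$ does not vanish identically in $\{-1<t<0,\ r<1\}$. By the remark after Lemma 2.2, the rescaled point $\mathfrak p$ satisfies $t-r\ge-2$. Taking $R>2$, we see that $\Sigma_n$ does not meet $J^+(\mathfrak p)$.

Follow $\Sigma_n$ until the later of the rescaled time $L'$ and the time of $\mathfrak p$. That slice of $\Sigma_n$ is spacelike separated from $\mathfrak p$, and it tends to $\mathfrak p$ as $n\to\infty$. By Lemma 2.2 its energy tends to zero, a contradiction. ∎

## 8. An instanton in a long wave

In this section we prove Proposition 3.5.

### 8.1. The equation of motion

Fix $Q\in\mathcal M_k$, a cap, and a wave (3.1) with $\zeta=\zeta^0\otimes\xi$. On the time axis, its self-dual magnetic field is
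$$h'(t)\Big(\int\omega\wedge\zeta^0\,d\omega\Big)^+\otimes\xi.$$
For each $\omega$, the map $\zeta^0\mapsto(\omega\wedge\zeta^0)^+$ is an isomorphism from $\omega^\perp$ onto the self-dual 2-forms. So we can prescribe the constant 2-form above arbitrarily, with $\zeta^0$ supported in the cap.

Let $V_\lambda$ be the solution of Lemma 3.1(2), rescaled so that the instanton has its original size. It is an incoming wave over $Q$, with cost independent of $\lambda$. Its free part is $A^*=\lambda\mathfrak a(\lambda t,\lambda x)$.

**Lemma 8.1.** *Given $I$ and $\xi$, one can choose $\zeta^0$, supported in the cap, so that the following holds. Let $\gamma:[0,s_1]\to\mathcal M_k$ solve*
$$\nabla_s\dot\gamma=h'(s)\,I\xi_{\mathcal M}(\gamma),\qquad \gamma(0)=Q,\qquad \dot\gamma(0)=0, \tag{8.1}$$
*and suppose that $\mathcal E(\mathfrak a)$ is below a universal constant. Then for small $\lambda$ the solution $V_\lambda$ exists up to time $s_1/\lambda$. For $s<s_1$, we have $V_\lambda(s/\lambda+t,x)\rightharpoonup\gamma(s)$ as $\lambda\to0$, with total defect at most $\mathcal E(\mathfrak a)$.*

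*Proof.* Write $A=V_\lambda$, with electric field $E$ and magnetic field $B$. Put $P=\sqrt2B^+$ and $\mathscr D=\sqrt2\,\mathbf D^+$. In the temporal gauge, (1.1) and the Bianchi identity give
$$\partial_tE=-\mathscr D^*P,\qquad \partial_tP=\mathscr DE,\qquad \mathbf D^*E=0.$$
For 1-forms, set $b\wedge e=\sqrt2\,[b\wedge e]^+$, which is symmetric in $b$ and $e$. Let $b\lrcorner$ be the adjoint of $b\wedge$. Norms without subscripts are now those of $L^2(\mathbb R^4)$.

**Step 1: Relative equations.** Use the decaying gauge of $Q$ on $\mathbb R^4\setminus\{0\}$ at $t=0$, and the temporal gauge afterwards. Let $s=\lambda t$, let a dot denote $\partial_s$, and write
$$A=A^*+b,\qquad E=\lambda^2\mathsf e+\lambda e,\qquad P=\lambda^2(\mathsf p+q).$$
Here $\lambda^2\mathsf e$ and $\lambda^2\mathsf p$ are the fields of $A^*$. The functions $\mathsf e$, $\mathsf p$ and their $s$-derivatives are uniformly bounded.

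The gauge is singular at $x=0$, where $b=O(|x|^{-1})$. This does no harm: $b\in L^2$, and $e$, $q$ and their $s$-derivatives are $H^1$ sections of the bundle of $A$. Subtracting the equations for $A^*$, we obtain
$$\dot b=e,\qquad \dot e=-\mathscr D^*q-b\lrcorner\mathsf p,\qquad \lambda^2\dot q=\mathscr De+\lambda\,b\wedge\mathsf e,\qquad |\mathbf D^*e|\lesssim\lambda|b|. \tag{8.2}$$
By Lemma 3.1(2), at $s=0$ the quantities $b-Q$, $e$, $\dot e$, $\lambda q$ and $\lambda\dot q$ are all $O(\lambda)$ in $L^2$. The energy estimate for (8.2) gives at once
$$\|b\|+\|e\|+\lambda\|q\|\lesssim1. \tag{8.3}$$

**Step 2: Higher order bounds.** Let $K_0$ be the maximum of the curvature along $\gamma$, and let $\epsilon_1$ be a small universal constant. We make the bootstrap assumption
$$\|(|B|-K_0)_+\|\le\epsilon_1. \tag{8.4}$$
By the topological lower bound $\|B\|^2\ge\mathcal E(Q)$, we have $\|E\|^2\le\mathcal E(\mathfrak a)$. So (A) shows that the solution persists as long as (8.4) holds.

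Put $\mathcal N^2=\|\dot e\|^2+\lambda^2\|\dot q\|^2$. The Weitzenböck formulas give
$$\|\mathbf Dq\|^2\lesssim\|\mathscr D^*q\|^2+\int|P||q|^2,\qquad \|\mathbf De\|^2\lesssim\|\mathscr De\|^2+\|\mathbf D^*e\|^2+\int|B||e|^2,$$
with the full covariant gradient on the left. Use (8.2)–(8.4) and the embedding $\dot H^1\subset L^4$. This yields
$$\|\mathbf Dq\|\lesssim1+\mathcal N,\qquad \|\mathbf De\|\lesssim1+\lambda\mathcal N. \tag{8.5}$$

Now differentiate (8.2) in $s$, noting that $\dot{\mathscr D}=(e+\lambda\mathsf e)\wedge$. The energy identity for $(\dot e,\dot q)$ is
$$\frac d{ds}\Big(\frac12\mathcal N^2-\langle q,e\wedge e\rangle\Big)=-3\langle q,e\wedge\dot e\rangle+O(1+\mathcal N).$$
While $\lambda\mathcal N\le1$, (8.5) shows that the correction term is $O(1+\mathcal N)$ and the right side is $O(1+\mathcal N^2)$. Hence
$$\mathcal N+\|\mathbf Dq\|+\|\mathbf De\|\lesssim1,$$
uniformly in $\lambda$.

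**Step 3: The limit system.** By these bounds, a subsequence of $(b,e)$ converges in $C_sL^2_{loc}$, and $q$ converges weakly. Let $\bar{\mathsf p}(s)$ be the value of $\mathsf p$ at $x=0$. The limit satisfies
$$\dot b=e,\qquad \dot e=-\mathscr D^*q-b\lrcorner\bar{\mathsf p},\qquad \mathscr De=0,\qquad F^+[b]=0,\qquad (b,e)(0)=(Q,0), \tag{8.6}$$
where $\mathscr D$ now refers to the connection $b$. It has the regularity $e\in L^\infty H^1$, $\dot e\in L^\infty L^2$ and $q\in L^\infty\dot H^1$.

We exhibit a second solution of (8.6). Write $\bar{\mathsf p}=h'(s)\,\varpi\otimes\xi$, with $\varpi$ a constant self-dual 2-form. Then
$$b\lrcorner\bar{\mathsf p}=\mathscr D^*\bar{\mathsf p}.$$
The projection of this form onto $T\mathcal M_k$ is $h'\mathscr D^*(\varpi\otimes\phi)$, with $\phi$ as in (F). This is a constant multiple of $h'I\xi_{\mathcal M}$, where $I$ is the complex structure determined by $\varpi$. We choose $\varpi$ so that the projection equals $-h'I\xi_{\mathcal M}$.

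Let $\bar b$ be the horizontal lift of $\gamma$, and let $\bar e=\partial_s\bar b$. By (8.1), the form $\partial_s\bar e+\bar b\lrcorner\bar{\mathsf p}$ is orthogonal to $T\mathcal M_k$. It is also divergence free. So it equals $-\bar{\mathscr D}^*\bar q$ for some $\bar q\in\dot H^1$. Thus $(\bar b,\bar e,\bar q)$ solves (8.6).

The covariant Laplacian of $\bar q+\bar{\mathsf p}$ is $\bar e\wedge\bar e=O(\langle x\rangle^{-6})$. Hence $\bar q\in L^\infty$, and $\bar e,\partial_s\bar e\in L^4$.

**Step 4: Uniqueness for the limit system.** The differences between the two solutions satisfy
$$\delta\dot e=-\mathscr D^*\delta q-\delta b\lrcorner(\bar q+\bar{\mathsf p}),\qquad \mathscr D\,\delta e=-\delta b\wedge\bar e.$$
Differentiating the second equation in $s$ gives
$$\|\mathscr D\,\delta\dot e\|_{L^{4/3}}\lesssim\|\delta e\|+\|\delta b\|.$$
Since $F^+[b]=0$, we have $\|\delta q\|_{L^4}\lesssim\|\mathscr D^*\delta q\|$. Pair the first equation with $\mathscr D^*\delta q$. We obtain
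$$\|\mathscr D^*\delta q\|+\|\delta\dot e\|\lesssim\|\delta e\|+\|\delta b\|,$$
and therefore $b=\bar b$.

**Step 5: Closing the bootstrap.** Suppose that $s_\lambda\to s$, and that (8.4) holds up to time $s_\lambda$. By Steps 3 and 4, $B(s_\lambda)\rightharpoonup F[\bar b(s)]$ and $E(s_\lambda)\rightharpoonup0$. The limit has energy $\mathcal E(Q)$, whereas $V_\lambda$ has energy $\mathcal E(Q)+\mathcal E(\mathfrak a)$. So the total defect is at most $\mathcal E(\mathfrak a)$. If $\mathcal E(\mathfrak a)<\epsilon_1^2$, this improves (8.4), and the lemma follows. ∎

### 8.2. Proof of Proposition 3.5

Write $Y=I\xi_{\mathcal M}$. We look for $h=H'$ of small cost such that the solution of (8.1) travels for time $\tau$ along the flow of $Y$. By (3.3), the cost is comparable to $\|H\|_{\dot H^{1/2}}^2$, and this norm does not control $\sup|H|$.

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
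$$H(s)=\tau\,\chi\Big(\frac1m\log\frac1{|s-3|}\Big).$$
Subtract from $H$ a bump function of size $O(e^{-m})$, supported in $(4,5)$, so that $\int H=0$. Then $h=H'$ satisfies the moment conditions in (3.1). Moreover $H(3)=\tau$, $H$ is nondecreasing on $[0,3]$, and
$$\|H\|^2_{\dot H^{1/2}}+\int_0^3(3-s)\dot H^2\,ds\lesssim\frac1m.$$

By (8.1), the vector field $w=\dot\gamma-\dot H\,Y(\gamma)$ satisfies
$$\nabla_sw=-\dot H\,\nabla_wY-\dot H^2\,\nabla_YY.$$
Suppose that $\gamma$ stays in a compact neighborhood of the arc $\{\exp(\sigma Y)Q:0\le\sigma\le\tau\}$. Since $\int_0^3|\dot H|=\tau$, Gronwall's lemma gives $|w(s)|\lesssim\int_0^s\dot H^2$. Hence
$$\int_0^3|w|\,ds\lesssim\frac1m.$$
The curve $\exp(-H(s)Y)\gamma(s)$ has speed $O(|w|)$. So for large $m$, the curve $\gamma$ does stay in this neighborhood, exists slightly beyond $s=3$, and satisfies
$$\operatorname{dist}\big(\gamma(3),\exp(\tau Y)Q\big)\lesssim\frac1m.$$

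Now let caps $\Gamma_j$ be given. For each $j$, choose $\zeta^0$ supported in $\Gamma_j$ as in Lemma 8.1. Next choose $m$ so large that both the cost and this distance are at most $1/j$. Finally choose $\lambda=\lambda_j$ sufficiently small. By Lemma 8.1, the translates $V_{\lambda_j}(3/\lambda_j+t,x)$ converge to $\exp(\tau Y)Q$. ∎
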